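# The stationary phase formula for holonomic D-modules in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the exponential factors of an algebraic holonomic D-module, along all formal arcs at once, are given by an effective algebraic Lagrangian cycle, which in general is not conic. The Fourier transform acts on every such cycle by the rotation $(x,\xi)\mapsto(\xi,-x)$. This gives the stationary phase formula for arbitrary holonomic modules in any dimension, and a similar formula for direct images. We also identify the numerical Grothendieck group of holonomic modules with a group of classes of Lagrangian cycles, and construct in all dimensions the logarithmic families proposed by Kontsevich.

## 1. Introduction

### 1.1. Previous results

On the affine line, the exponential factors of the Fourier transform $\widehat M$ of a holonomic module $M$ are the Legendre transforms of those of $M$. This stationary phase formula goes back to [Ma, BE, Sa1]. D'Agnolo and Kashiwara [DK] gave a microlocal proof, and Kudomi and Takeuchi [KT1] expressed it through a non-conic Lagrangian cycle.

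In higher dimension, Ito and Takeuchi [IT] treated regular modules. The most general result I know is Takeuchi's [Ta]. It covers modules whose composition factors are regular modules twisted by exponentials of rational functions, and it raises the case of arbitrary holonomic modules as a problem. Roucairol [Ro] computed direct images on a curve for such twisted modules.

Two constructions attach non-conic Lagrangians to more general modules. For a meromorphic flat bundle, Mochizuki [Mo2] uses harmonic bundles to obtain a Lagrangian cover of the smooth locus that carries the irregular values. This cover omits components over the singular locus, which do contribute to $\widehat M$ (Example 8.2). For any holonomic module, Kontsevich [Ko] introduced the $p$-cycles, which Bitoun [Bi] proved to be Lagrangian. Kontsevich defined "logarithmic families" of plane curves to contain these cycles for all large $p$, and proposed that such families exist in every dimension.

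### 1.2. Definitions

Varieties are smooth, affine and complex unless stated otherwise. Let $G(X)$ be the Grothendieck group of holonomic $D_X$-modules. We write $f^*$ and $\otimes$ for the derived $\mathcal O$-module operations, $f_*$ for the D-module direct image, and $\chi(X,M)$ for the Euler characteristic of the direct image to a point. A class $M$ is *numerically trivial* if $\chi(X,M\otimes N)=0$ for all $N\in G(X)$. For a closed form $\omega$, let $E^\omega=(\mathcal O,d+\omega)$.

Let $K=\bigcup_m\mathbb C((t^{1/m}))$, with valuation ring $\mathfrak o$. For $\beta\in K\,dt$, let $\int\beta\in K/\mathfrak o$ be the polar part of a primitive, with the logarithmic term discarded. Write $e^f$ for the basis elements of the group ring $\mathbb Z[K/\mathfrak o]$. An *arc* is a point $\gamma\in X(K)$.

By the Levelt–Turrittin theorem, a finite-dimensional differential module $V$ over $K$ is an iterated extension of modules $(K,d+\beta_j)$. Put $\operatorname{ex}V=\sum_j e^{\int\beta_j}$. The exponential factors of a holonomic module are recorded by the function
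$$\Phi_M(\gamma)=\sum_i(-1)^i\operatorname{ex}H^i\big(K\otimes^L_{\gamma,\mathcal O_X}M\big).$$
It is additive in $M$ and satisfies $\Phi_{f^*M}=\Phi_M\circ f$ and $\Phi_{M\otimes N}=\Phi_M\Phi_N$. For arcs in the open set where $M$ is a connection, it is the usual multiset of exponential factors. Such arcs may tend to any singular point or to infinity.

Let $\operatorname{Lag}(X)$ be the free abelian group on the closed irreducible Lagrangian subvarieties of $T^*X$, and let $\lambda=\xi\,dx$. If the components of $\Lambda\in\operatorname{Lag}(X)$ are finite over $X$, put
$$\operatorname{Act}_\Lambda(\gamma)=\sum_{y\in\Lambda(K),\ y\mapsto\gamma}\operatorname{mult}(y)\,e^{\int y^*\lambda}.$$
Here $\operatorname{mult}(y)$ is the intersection multiplicity of $\Lambda$ with the fibre. In §2 we extend $\operatorname{Act}_\Lambda$, by an explicit geometric procedure, to a function $\Phi_\Lambda$ defined for every Lagrangian cycle.

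We call $\Lambda$ a **spectral cycle** of $M$ if $\Phi_\Lambda=\Phi_M$. Two cycles are **logarithmically equivalent** if they have the same $\Phi$.

### 1.3. New results

**Theorem A.**

1. Every holonomic module has an effective spectral cycle. Every Lagrangian cycle is a spectral cycle of some class in $G(X)$.
2. $\Phi_M=0$ if and only if $M$ is numerically trivial.
3. For every spectral cycle $\Lambda$ of $M$, the characteristic cycle is $CC(M)=\lim_{\hbar\to0}\hbar\Lambda$, where $\hbar$ scales the fibres.

In particular, there is a canonical isomorphism
$$G(X)/\text{numerical equivalence}\ \simeq\ \operatorname{Lag}(X)/\text{logarithmic equivalence}.$$

For $\alpha\in Sp_{2n}(\mathbb C)$ and a module $M$ on $X\times\mathbb A^n$, define $\alpha_*M$ by letting each linear form $\ell(x,\xi)$ act through the operator $(\ell\circ\alpha)(x,\partial)$. The Fourier transform is $\widehat M=F_*M$, where $F(x,\xi)=(\xi,-x)$.

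**Theorem B (stationary phase).** Let $\Lambda$ be any spectral cycle of $M$.

1. On $X\times\mathbb A^n$, the cycle $\alpha\Lambda$ is a spectral cycle of $\alpha_*M$ for every $\alpha\in Sp_{2n}(\mathbb C)$. In particular $\Phi_{\widehat M}=\Phi_{F\Lambda}$ on all arcs.
2. Let $M$ be a holonomic module on $\mathbb A^n$. Let $\Omega$ be the dense open subset of the dual space over which $\Lambda$ is finite under $(x,\xi)\mapsto\xi$. Then $\widehat M$ is a connection on $\Omega$, and for every arc $w$ in $\Omega$,
$$\boxed{\ \Phi_{\widehat M}(w)=\sum_{x:\ (x,w)\in\Lambda(K)}\operatorname{mult}(x,w)\;e^{\int w\,dx\,-\,\langle x,w\rangle}\ }$$
3. For every morphism $f:X\to X'$, the explicit cycle $f_*\Lambda$ of §2 is a spectral cycle of $f_*M$.

The exponent in (2) is the Legendre transform of the phase $\int w\,dx$. Since *any* spectral cycle may be used, the formula can be applied knowing only the exponential factors of $M$; see §8. As in [DK], we compute exponential factors and their multiplicities, not formal monodromy or Stokes data.

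A **logarithmic family** is the set of effective cycles in one logarithmic equivalence class. We measure degrees in $T^*\mathbb A^N$, using a closed embedding $X\subset\mathbb A^N$.

**Theorem C.**

1. The members of a logarithmic family have the same degree and form a constructible subset of the Chow variety. For $X=\mathbb A^1$ these are the families of [Ko, §3.4].
2. Let $M$ be a holonomic module and $P$ the family of its effective spectral cycles. There are models of $X,M,P$ over a finitely generated ring $R\subset\mathbb C$ such that, for every homomorphism $R\to\overline{\mathbb F}_p$, the $p$-cycle of the reduction of $M$ lies in $P(\overline{\mathbb F}_p)$.

The proof assembles the $p$-cycles of $M$ into one complex cycle $\mathcal A(M)$. We show that $\mathcal A$ is surjective, commutes with localization, and computes exponential factors. An index argument then lets us replace $\mathcal A(M)$ by any spectral cycle. We use neither the irregular Riemann–Hilbert correspondence nor the Kedlaya–Mochizuki theorem. For standard facts on D-modules see [HTT].

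## 2. Operations on Lagrangian cycles

The *limit* at $s=0$ of a family of cycles is the intersection of the closure of its total space in $T^*X\times\mathbb A^1_s$ with the divisor $s=0$. A limit of Lagrangian cycles is Lagrangian. Write $\tau_\omega$ for fibrewise translation by a closed form $\omega$.

**Closed embeddings.** For $i:S\hookrightarrow X$, let $i_*\Lambda$ be the inverse image of $\Lambda$ under $\rho:T^*X|_S\to T^*S$. The fibres of $\rho$ are the characteristic leaves of the coisotropic variety $T^*X|_S$. Hence $i_*$ identifies $\operatorname{Lag}(S)$ with the Lagrangian cycles lying over $S$.

**Localization.** For $j:U=\{g\neq0\}\hookrightarrow X$ and $\Lambda\in\operatorname{Lag}(U)$, put
$$j_*\Lambda=\lim_{s\to0}\tau_{s\,d\log g}\Lambda .$$
For conic cycles this is Ginzburg's construction [Gi].

**Restriction.** Let $i:H=\{g=0\}\hookrightarrow X$, with $dg\ne0$ along $H$. Define $i^*\Lambda$ by
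$$i_*i^*\Lambda=j_*(\Lambda|_U)-\Lambda .$$

**Direct image.** Factor $f:X\to X'$ through a closed embedding $e:X\to X'\times\mathbb A^N$. Let $f_*\Lambda$ be the restriction of $F(e_*\Lambda)$ to $X'\times\{0\}$, taken one coordinate at a time.

**Definition of $\Phi_\Lambda$.** Let $S$ be the Zariski closure of the arc $\gamma$. Shrink $X$ around the generic point of $S$, so that $S$ is the last member of a flag of smooth principal hypersurfaces. Restricting along the flag gives $\Lambda_S\in\operatorname{Lag}(S)$. After shrinking again, $\Lambda_S$ is finite over $S$. Put
$$\Phi_\Lambda(\gamma)=\operatorname{Act}_{\Lambda_S}(\gamma).$$
We show in §§3–4 that none of these constructions depends on the choices.

For $L$ irreducible and finite over $X$, let
$$P_L(T;v)=\operatorname{Norm}_{L/X}(T-\langle\xi,v\rangle)\in\mathcal O(TX)[T].$$
Extend this multiplicatively to effective finite cycles. Over any point, $P_\Lambda=\prod_y(T-\langle y,v\rangle)^{\operatorname{mult}(y)}$. Thus, counting roots with multiplicity,
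$$\operatorname{Act}_\Lambda(\gamma)=\sum_{P_\Lambda(a;\,t\gamma')=0}e^{\int a\,dt/t}.\tag{2.1}$$

**Lemma 2.1.** If $\Lambda$ is finite over $X$, then $i^*\Lambda=\rho_*(\Lambda\cdot\{g=0\})$, and $\Phi_\Lambda=\operatorname{Act}_\Lambda$ on all arcs.

*Proof.* We may take $\Lambda=L$ irreducible and $dg$ nowhere zero. The map
$$\mu:L\times\mathbb A^1\to T^*X\times\mathbb A^1,\qquad (y,u)\mapsto(y+u\,dg,\ ug)$$
is finite, because $L$ is finite over $X$. Over $U$ it is an isomorphism onto the family $\tau_{s\,d\log g}L$. Therefore
$$j_*(L|_U)=\mu_*\operatorname{div}(ug)=L+i_*\rho_*\operatorname{div}_L(g),$$
which is the first claim.

At a generic point of $H$, the algebra $\mathcal O_L$ is free over the local ring of $X$, so its norm commutes with reduction modulo $g$. Hence $P_{i^*L}=P_L|_{TH}$. Apply this along a flag and use (2.1). ∎

## 3. The arithmetic cycle

### 3.1. Reduction modulo an infinite prime

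We use a device from [Ts, BK]. Fix primes $p_\nu\to\infty$, the fields $k_\nu=\overline{\mathbb F}_{p_\nu}$, and a non-principal ultrafilter on $\mathbb N$. The ultraproduct of the $k_\nu$ is algebraically closed, of characteristic zero, and has the cardinality of the continuum. Fix an isomorphism of it with $\mathbb C$. Statements involving $\nu$ are meant for almost all $\nu$, in the sense of the ultrafilter.

The inclusion of a finitely generated ring $R\subset\mathbb C$ is induced by homomorphisms $R\to k_\nu$. Almost all of these lie in any given dense open subset of $\operatorname{Spec}R$. So finitely presented objects over $\mathbb C$ have reductions, denoted by a subscript $\nu$. By spreading out, the operations on cycles in §2 commute with reduction.

Conversely, a sequence of effective cycles of fixed dimension and bounded degree in affine space is the reduction of a unique complex cycle. Indeed, the components are cut out set-theoretically by equations of bounded degree, and one takes the limits of the coefficients.

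In characteristic $p$ we use differential operators without divided powers. By generic freeness, applied to a good filtration, finitely generated modules over $D_X$ or $D_X[s]$ have $R$-free models. Reduction therefore preserves exact sequences of such modules, and it commutes with taking the associated graded module of a good filtration.

### 3.2. The $p$-cycle

Let $X$ be smooth of dimension $n$ over $\overline{\mathbb F}_p$. The rules $\sigma(f)=f^p$ for functions and $\sigma(v)=v^p-v^{[p]}$ for vector fields define a ring isomorphism from $\mathcal O(T^*X)$ onto the centre of $D_X$. Over this centre, $D_X$ is Azumaya of rank $p^{2n}$ [BMR].

Through $\sigma$, a coherent $D_X$-module $M$ is a coherent sheaf on $T^*X$. If its support has dimension at most $n$, its *$p$-cycle* is
$$\operatorname{cyc}(M)=p^{-n}[M]_n,$$
where $[M]_n$ is the $n$-dimensional cycle of the sheaf. The coefficients are integers by the Azumaya property. This is Kontsevich's cycle, with the Frobenius twist absorbed into $\sigma$.

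We use **Bitoun's theorem** [Bi]: for a model over $R$ of a holonomic module, the support of the reduction is Lagrangian at all closed points of a dense open subset of $\operatorname{Spec}R$.

We also use the formulas of Jacobson and Cartier,
$$(\partial+a)^p=\partial^p+a^p+\partial^{p-1}(a),\qquad (C\omega)(v)^p=\omega(v^{[p]})-v^{p-1}(\omega(v)).\tag{3.1}$$
Here $C$ is the $p^{-1}$-linear Cartier operator on closed forms. It kills $df$ and fixes $d\log g$. These formulas give
$$\operatorname{cyc}(M\otimes E^\omega)=\tau_{\omega-C\omega}\operatorname{cyc}(M),\qquad \operatorname{cyc}(E^\omega)=\operatorname{graph}(\omega-C\omega).\tag{3.2}$$

**Proposition 3.1.** For each holonomic module $M$ there is a unique effective $\mathcal A(M)\in\operatorname{Lag}(X)$ with $\mathcal A(M)_\nu=\operatorname{cyc}(M_\nu)$. This defines a homomorphism $\mathcal A:G(X)\to\operatorname{Lag}(X)$. It commutes with open restriction, with direct image under closed embeddings and finite étale maps, and with $Sp_{2n}(\mathbb C)$.

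*Proof.* We first check the compatibilities for $\operatorname{cyc}$. The map $\sigma$ commutes with étale maps, which handles open restriction and finite étale direct image.

For a closed embedding of codimension $c$, locally $i_*M=M[\partial_1,\dots,\partial_c]$. As a sheaf on $T^*X$, this is a sum of $p^c$ copies of $\rho^*M$.

For $p>2$ and a linear form $\ell$, we have $\sigma(\ell)=\ell(x,\partial)^p$. This gives symplectic equivariance.

It remains to bound degrees, and we may assume $X=\mathbb A^n$. We follow [Bi]. Take a good Bernstein filtration $B$ on $M$. Then $\dim B_mM_\nu=\dim B_mM\sim e\,m^n/n!$, with $e$ independent of $\nu$. Some $B_cM_\nu$ generates $M_\nu$ over the centre, and a polynomial of degree $d$, acting through $\sigma$, maps it into $B_{pd+c}M_\nu$. Comparing Hilbert polynomials gives $\deg[M_\nu]_n\le p^ne$.

So $\deg\operatorname{cyc}(M_\nu)\le e$, and $\mathcal A(M)$ exists. It is Lagrangian by Bitoun's theorem, and additive because reduction is exact. ∎

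### 3.3. Localization and the conic limit

We use the following fact twice [Fu, Lemma A.2.7]. Let $\mathcal N$ be coherent on $T^*X\times\mathbb A^1_s$, with support of dimension at most $n+1$ near $s=0$. If $s$ acts injectively, then
$$[\mathcal N/s\mathcal N]_n=[\mathcal N]_{n+1}\cdot\{s=0\}.\tag{3.3}$$

**Proposition 3.2.** For $j:U=\{g\ne0\}\hookrightarrow X$, we have $\mathcal A(j_*M)=j_*\mathcal A(M)$.

*Proof.* Choose generators $m_i$ of $M$ over $D_U$. Bernstein's functional equation gives a monic polynomial $b$ and operators $Q_i(s)\in D_X[s]$ with
$$b(s+a)\,g^{s+a}m_i=Q_i(s+a)\,g^{s+a+1}m_i\qquad(a\in\mathbb Z).\tag{3.4}$$
Replacing $m_i$ by $g^{-c}m_i$ with $c\gg0$, we may assume that $b$ has no negative integer root.

Put $N^a=\sum_iD_X[s]g^{s+a}m_i$ and $N=N^0$. The union of the $N^a$ is $M[s]g^s$. For $a<0$, the quotient $N^a/N^{a+1}$ is killed by $b(s+a)$, so $s$ is invertible on it. Hence there is an exact sequence
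$$0\to N\xrightarrow{s}N\to j_*M\to0,$$
and it stays exact after reduction. View $N_\nu$ as a coherent sheaf on $T^*X_\nu\times\mathbb A^1_s$, extending $\sigma$ by $\sigma(s)=s$.

Over $U$ we have $N_\nu=M_\nu[s]g^s$. For a coordinate vector field $\partial$, (3.1) gives
$$\big(\partial+s\,\partial(g)/g\big)^p=\partial^p+(s^p-s)\big(\partial(g)/g\big)^p .$$
So over $U$ the cycle of $N_\nu$ is $p^n$ times the family $\tau_{(s^p-s)d\log g}\operatorname{cyc}(M_\nu)$.

We must exclude further components over $g=0$. An $R$-free model of $N$ embeds in $N$. Thus all the relations (3.4) with $a\geq0$ hold in one model, and hence in $N_\nu$. Composing those with $0\le a<p$ gives
$$\prod_{a=0}^{p-1}b(s+a)\cdot N_\nu\subset g^pN_\nu=\sigma(g)N_\nu .$$
Any component of the support contained in $\{g=0\}$ therefore lies in a single fibre $s=\text{const}$. That fibre is not $s=0$, because $s$ acts injectively.

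Near $s=0$, the cycle of $N_\nu$ is thus the closure of its part over $U$. The map $s\mapsto s^p-s$ is étale at $0$, so (3.3) gives $\operatorname{cyc}((j_*M)_\nu)=j_*\operatorname{cyc}(M_\nu)$. ∎

**Corollary 3.3.** The map $\mathcal A$ commutes with restriction to smooth principal hypersurfaces and with all direct images.

*Proof.* In $G(X)$ we have $i_*i^*M=j_*(M|_U)-M$, which gives the first claim. The direct image along $X'\times\mathbb A^N\to X'$ is the Koszul complex of $\partial_1,\dots,\partial_N$. This is the restriction of the partial Fourier transform to $X'\times\{0\}$, which gives the second. ∎

The next statement was predicted in [Ko, §2.4].

**Proposition 3.4.** $\lim_{\hbar\to0}\hbar\mathcal A(M)=CC(M)$.

*Proof.* Take the Rees module of a good order filtration, with Rees variable $\hbar$, and reduce it. It is finite over the central subring generated by $\sigma(f)$, $\hbar^p\sigma(v)$ and $\hbar$, and it has no $\hbar$-torsion.

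Where $\hbar\neq0$, its cycle is $p^n$ times the family $\hbar^p\operatorname{cyc}(M_\nu)$. Its fibre at $0$ is the Frobenius direct image of $\operatorname{gr}M_\nu$, whose cycle is $p^nCC(M)_\nu$. The flat base change $\hbar\mapsto\hbar^p$ does not change the limit. Apply (3.3). ∎

### 3.4. Surjectivity

**Lemma 3.5.** For every closed form $\theta$ on $Y$, there is a closed form $\omega$ with $\mathcal A(E^\omega)=\operatorname{graph}\theta$.

*Proof.* Choose a smooth projective compactification $\overline Y$ with simple normal crossing boundary $D$. Put $V=H^0(\overline Y,\Omega^1(\log D))$. Its elements are closed [De2, 3.2.14], and its formation commutes with reduction.

Let $\beta$ be a closed section of $\Omega^1(\log D)(mD)$ in characteristic $p>m$. For each local logarithmic vector field $v$, Cartier's formula shows that $(C\beta)(v)^p$ has poles of order at most $m$. So $(C\beta)(v)$ has no poles. Thus $C\theta_\nu\in V_\nu$ and $C(V_\nu)\subset V_\nu$.

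The map $1-C$ is surjective on $V_\nu$. Indeed, $V_\nu$ is the sum of a subspace on which $C$ is nilpotent and a subspace with a basis fixed by $C$, and $a\mapsto a-a^{1/p}$ is surjective on $k_\nu$.

Solve $(1-C)\eta_\nu=C\theta_\nu$ in $V_\nu$. Since $V$ is finite-dimensional, the $\eta_\nu$ are the reductions of some $\eta\in V$. Then $\omega=\theta+\eta$ satisfies $(1-C)\omega_\nu=\theta_\nu$. Apply (3.2). ∎

**Proposition 3.6.** The map $\mathcal A:G(X)\to\operatorname{Lag}(X)$ is surjective.

*Proof.* Let $L$ be an irreducible Lagrangian, and let $W$ be the closure of its image in $X$. Choose a principal open set $U$ such that $S=W\cap U$ is nonempty and smooth, and $L|_U=i_*Y$ with $Y\subset T^*S$ finite étale over $S$.

Let $\pi:Y\to S$ be the projection. The form $\theta=\lambda|_Y$ is closed, and $\pi_*\operatorname{graph}\theta=Y$. With $\omega$ as in Lemma 3.5, the cycle $L-\mathcal A(j_*i_*\pi_*E^\omega)$ lies over $W\setminus S$. Conclude by induction on $\dim W$. ∎

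It follows that the operations $j_*$, $i^*$ and $f_*$ on cycles do not depend on the choices in §2.

## 4. The arithmetic cycle is spectral

The idea of comparing exponential factors with eigenvalues of the $p$-curvature appears in [Mo1]. We need this comparison on every formal arc.

**Proposition 4.1.** If $M$ is a connection, then $\Lambda=\mathcal A(M)$ is finite over $X$ and $\Phi_M=\operatorname{Act}_\Lambda$.

*Proof.* The reductions of $\Lambda$ are finite over the base, so $\Lambda$ is too. Fix an arc $\gamma$. We may assume that $M$ is free of rank $r$ and that $X$ has étale coordinates $x_i$.

*Step 1: the characteristic polynomial.* In characteristic $p$, let $\psi_i=\nabla_{\partial_i}^p$, and let $\mathsf F$ be the function field of $X_\nu$. Let $T,u_i$ be indeterminates. The determinant of $T-\sum u_i\psi_i$ over $\mathsf F^p$ is the $p^n$-th power of its determinant over $\mathsf F$. By the definition of the $p$-cycle, it is also the $p^n$-th power of $P_{\Lambda_\nu}(T;u)$ with $\sigma$ applied to the coefficients. Hence
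$$\det\nolimits_{\mathsf F}\Big(T^p-\sum_i v_i^p\psi_i\Big)=P_{\Lambda_\nu}(T;v)^p.\tag{4.1}$$

Put $\delta=t\partial_t$. The $p$-curvature commutes with pull-back. So along an arc in characteristic $p$, its value on $\delta$ is $\sum_i(\delta x_i)^p\psi_i$.

*Step 2: reducing the arc.* After ramifying $t$, the arc is defined over $\mathbb C((t))$, and some gauge transformation $\mathsf G\in GL_r(\mathbb C((t)))$ puts $\nabla_\delta$ in the form $\delta+Q+H$. Here $Q=\operatorname{diag}(q_1,\dots,q_r)$ with $q_j\in t^{-1}\mathbb C[t^{-1}]$, and $H$ has entries in $\mathbb C[[t]]$. Then $\Phi_M(\gamma)=\sum e^{\int q_j\,dt/t}$. By (2.1), we must show that the roots of $P_\Lambda(T;t\gamma')$ are the $q_j$ modulo $\mathfrak o$.

Inside the ultraproduct of the fields $k_\nu((t))$, let $\mathfrak B$ be the ring of sequences of bounded pole order. It contains the henselian valuation ring given by the ultraproduct of the $k_\nu[[t]]$, so it is itself a henselian valuation ring. Taking limits coefficientwise gives a surjection $\mathfrak B\to\mathbb C((t))$, which is the residue map and commutes with $\delta$.

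Since $X$ is smooth, $\gamma$ lifts to $X(\mathfrak B)$. Likewise $\mathsf G$ lifts to $GL_r(\mathfrak B)$. We obtain arcs $\gamma_\nu$ and bases of $\gamma_\nu^*M_\nu$ in which $\nabla_\delta=\delta+Q_\nu+H_\nu$. The matrices $H_\nu$ have bounded pole order and their limit has no pole. So they have entries in $k_\nu[[t]]$.

*Step 3: the eigenvalues.* Drop the index $\nu$ from the matrices, and form blocks according to the distinct $q_j$. We seek a gauge transformation $1+A$, with $A$ off the diagonal blocks and divisible by $t$, that replaces $H$ by a block diagonal matrix $H'$. The equations are
$$H'=(H+HA)_{\rm diag},\qquad [Q,A]=AH'-(H+HA)_{\rm off}-\delta A .$$
Division by a nonzero $q_i-q_j$ raises the $t$-adic order. So these equations have a solution by contraction, in any characteristic, and $H'$ is integral.

For $p$ larger than the pole order of $q$, we have $\delta^{p-1}q=q$. The $p$-curvature of the block $\delta+q+H'_q$ is therefore $q^p$ plus the $p$-curvature of $\delta+H'_q$, and the latter is an integral matrix. By (4.1), the roots of $P_{\Lambda_\nu}(T;t\gamma_\nu')$ are the $q_{j,\nu}$ plus integral elements. Grouping irreducible factors gives
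$$P_{\Lambda_\nu}(T;t\gamma_\nu')=\prod_q R_{q,\nu}(T-q_\nu).$$
Here $R_{q,\nu}\in k_\nu[[t]][T]$ is monic, and its degree is the multiplicity of $q$. Taking limits of coefficients gives the same factorization over $\mathbb C((t))$. ∎

**Corollary 4.2.** For all $M\in G(X)$, we have $\Phi_{\mathcal A(M)}=\Phi_M$. The function $\Phi_\Lambda$ is independent of the choices in §2.

*Proof.* Let $S$ be the closure of $\gamma$, and choose any flag as in §2. Corollary 3.3 gives $\mathcal A(M)_S=\mathcal A(M|_S)$, where $M|_S$ is the derived restriction. After shrinking $S$, the class $M|_S$ is a difference of connections, and Proposition 4.1 applies. Independence of choices follows from Proposition 3.6. ∎

Suppose $S$ is closed of codimension $c$ in a principal open subset of $X$. Base change for D-modules, Corollary 4.2 and surjectivity give
$$\Phi_{j_*i_*\Lambda}=(-1)^c\Phi_\Lambda\ \text{ on }S(K),\qquad \Phi_{j_*i_*\Lambda}=0\ \text{ on all other arcs}.\tag{4.2}$$

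## 5. Numerical equivalence

### 5.1. Good forms

Let $\omega$ be a closed form on $Y$, and let $(\overline Y,D)$ be a projective simple normal crossing compactification. Locally analytically,
$$\omega=d\varphi+\sum c_i\,d\log x_i,$$
where $\varphi$ is meromorphic with poles on $D$ and is unique up to a holomorphic function. Let $\Pi(\omega)=\sum m_a(\omega)D_a$ be the pole divisor of $\varphi$.

Call $\omega$ *good* if near each point of $\Pi(\omega)$ the function $\varphi$ is a unit divided by a monomial. This is an algebraic condition. It says that $\omega$, as a section of $\Omega^1(\log D)(\Pi(\omega))$, has nowhere vanishing residue along each component of $\Pi(\omega)$.

Finitely many closed forms can be made good simultaneously. Indeed, the fractional ideals $\mathcal O+\mathcal O\varphi$ glue, and they are algebraic by GAGA. Principalize them by blowing up in the boundary. Each is then locally generated by $1$ or by $\varphi$, which is goodness.

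We use two properties of a good form $\omega$.

**(G1)** For an arc $\gamma$ in $Y$ with centre $y\in\overline Y$, we have $\int\gamma^*\omega=0$ if and only if $y\notin\Pi(\omega)$.

**(G2)** Extend $E^\omega$ meromorphically to $\overline Y$. The local Euler characteristic of its unshifted analytic de Rham complex is $1$ on $Y$, is $-m_a(\omega)$ at points lying on $D_a$ alone, and is $0$ at all other points.

Property (G1) is immediate. Property (G2) is standard; see [Sa2, Ch. 8] and [KT2, §3]. To recall why, the moderate de Rham complex on the real blow-up is concentrated in degree zero. At a point on $l$ boundary components, the stalk is thus the compactly supported cohomology of a rank one local system on an open set $W\subset(S^1)^l$. If $\varphi$ is holomorphic, $W$ is the whole torus. Otherwise $W=\{\vartheta:\cos(\vartheta_0-m\cdot\vartheta)>0\}$, where $m$ is the vector of pole orders. Computing $\chi_c(W)$ gives (G2).

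### 5.2. Adapted stratifications

Let $\Lambda\in\operatorname{Lag}(X)$. By Noetherian induction, $X$ has a finite stratification with the following properties. Each stratum $S$ is connected and is cut out by a flag in a principal open set, and the components of $\Lambda_S$ are finite étale over $S$. Choose a connected finite étale cover $\pi:Y\to S$ that splits them:
$$\pi^*\Lambda_S=\sum_j n_j\operatorname{graph}\theta_j .$$
The forms $\theta_j$ are closed. Corollaries 3.3 and 4.2, with surjectivity, show that $\Phi_\Lambda=\Phi_{\Lambda_S}$ on $S(K)$. So Lemma 2.1 gives
$$\Phi_\Lambda(\pi\gamma)=\sum_j n_j\,e^{\int\gamma^*\theta_j}\qquad\text{for every }\gamma\in Y(K).\tag{5.1}$$

**Proposition 5.1.** If $\Phi_M=0$, then $CC(f_*M)=0$ for every morphism $f:X\to X'$. In particular, $CC(M)=0$ and $\chi(X,M)=0$.

*Proof.* Take a stratification adapted to $\mathcal A(M)$. By the excision triangles, $M$ is a signed sum of the direct images of its restrictions to the strata. So we may assume that there is one stratum.

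By Lemma 3.5, choose $\omega_j$ with $\mathcal A(E^{\omega_j})=\operatorname{graph}\theta_j$, and put $N=\sum n_jE^{\omega_j}$. Then $\Phi_N=0$ by (5.1), and $\mathcal A(\pi_*N)=\deg\pi\cdot\mathcal A(M)$. Corollary 3.3 and Proposition 3.4 give
$$CC((f\pi)_*N)=\deg\pi\cdot CC(f_*M).$$

Choose $\overline Y$ so that all $\omega_j$ are good and $f\pi$ extends to a map into a smooth compactification of $X'$. Evaluating $\Phi_N=0$ on a constant arc gives $\sum n_j=0$. Evaluating it on an arc transverse to $D_a$ at a general point, and taking pole orders, gives $\sum_jn_jm_a(\omega_j)=0$.

By (G2), the de Rham complex of the meromorphic extension of $N$ has local Euler characteristic zero everywhere. The de Rham functor commutes with proper direct images, so the same holds for $(f\pi)_*N$. Kashiwara's local index theorem gives $CC((f\pi)_*N)=0$. ∎

**Proposition 5.2.** $\Phi_M=0$ if and only if $M$ is numerically trivial.

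*Proof.* If $\Phi_M=0$, then $\Phi_{M\otimes N}=0$ for every $N$, and Proposition 5.1 applies.

Conversely, let $M$ be numerically trivial. The projection formula shows that numerical triviality is preserved by both $f^*$ and $f_*$.

*Algebraic arcs.* Suppose that the closure of $\gamma$ has dimension at most one. Then $\gamma$ is the image of a nonconstant arc of a smooth curve $\Gamma$ mapping to $X$. Let $V$ be the pull-back of $M$ to $\Gamma$. After passing to an open subset of a finite cover, we may assume that $V$ is a difference of connections, that the centre $a$ of the arc lies in $\overline\Gamma\setminus\Gamma$, and that the exponential factors at $a$ are unramified. Write them as $\sum n_\varphi e^\varphi$, with $\varphi\in z^{-1}\mathbb C[z^{-1}]$ for a local parameter $z$. Restriction to a point shows that $V$ has rank zero.

Given $h\in z^{-1}\mathbb C[z^{-1}]$, choose a rational function $\tilde h$ with polar part $h$ at $a$ and no other pole in $\overline\Gamma\setminus\Gamma$. Let $\Gamma^\circ\subset\Gamma$ be the complement of its poles. Deligne's index formula [De1, II.6.21] says that the de Rham Euler characteristic of a connection on $\Gamma^\circ$ is its rank times $\chi(\Gamma^\circ)$, minus the sum of its irregularities.

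Apply this to $V\otimes E^{d\tilde h}$, whose rank and Euler characteristic vanish. The new punctures contribute nothing, because the rank is zero. The contributions of the old punctures other than $a$ do not depend on $h$. Hence
$$\sum_\varphi n_\varphi\deg(\varphi+h)$$
is independent of $h$, where $\deg$ is the pole order and $\deg0=0$. Compare $h=-\varphi_0$ with $h=-\varphi_0+c/z$ for general $c$. Only the term $\varphi=\varphi_0$ changes, and it changes by $n_{\varphi_0}$. So all $n_\varphi$ vanish, and $\Phi_M(\gamma)=0$.

*Arbitrary arcs.* The arc $\gamma$ factors through a smooth subvariety $S$, with étale coordinates, on which $M$ is a difference of connections. By Proposition 4.1, formula (2.1) and continuity of roots, $\Phi_M$ is $t$-adically locally constant on $S(\mathbb C((t^{1/m})))$. Truncate the coordinates of $\gamma$ and apply the inverse function theorem. This gives algebraic arcs arbitrarily close to $\gamma$, so $\Phi_M(\gamma)=0$. ∎

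## 6. Proofs of Theorems A and B

Theorem A(1) follows from Propositions 3.1 and 3.6 and Corollary 4.2. Theorem A(2) is Proposition 5.2.

Now let $\Lambda$ be any spectral cycle of $M$. Write $\Lambda=\mathcal A(M')$ with $M'\in G(X)$. Then $\Phi_{M-M'}=0$, so $M-M'$ is numerically trivial.

By Propositions 5.1 and 3.4, $CC(M)=CC(M')=\lim\hbar\Lambda$. This is Theorem A(3).

Direct images preserve numerical triviality. Hence
$$\Phi_{f_*M}=\Phi_{f_*M'}=\Phi_{\mathcal A(f_*M')}=\Phi_{f_*\Lambda},$$
which is Theorem B(3).

For holonomic modules, with $\mathbb D$ denoting duality, one has [HTT, Cor. 2.6.15]
$$\sum_i(-1)^i\dim\operatorname{Ext}^i_{D}(N,M)=\pm\chi(X,\mathbb DN\otimes M).$$
So numerical triviality can be defined using Ext groups, and it is preserved by $\alpha_*$. Hence
$$\Phi_{\alpha_*M}=\Phi_{\alpha_*M'}=\Phi_{\alpha\Lambda},$$
which is Theorem B(1).

Finally, $F\Lambda$ is finite over $\Omega$, so its conic limit there is a multiple of the zero section. By Theorem A(3), $\widehat M$ is a connection on $\Omega$. Lemma 2.1 and the identity
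$$F^*\lambda=-x\,d\xi=\xi\,dx-d\langle x,\xi\rangle$$
give the formula in Theorem B(2). ∎

## 7. Proof of Theorem C

By (4.2), we may assume $X=\mathbb A^N$.

**Degree.** The group $Sp_{2N}$ is transitive on the hyperplane at infinity $\mathbb P^{2N-1}$. The part at infinity of a Lagrangian has dimension $N-1$. A general translate of it therefore misses $\mathbb P(\{x=0\})\simeq\mathbb P^{N-1}$. So, for general $\alpha$, the cycle $\alpha\Lambda$ is finite over $\mathbb A^N$, of degree $\deg\Lambda$.

By Theorems A(1) and B(1) and Lemma 2.1, two cycles $\Lambda,\Lambda'$ are logarithmically equivalent if and only if
$$\operatorname{Act}_{\alpha\Lambda}=\operatorname{Act}_{\alpha\Lambda'}$$
for one, or equivalently every, $\alpha$ that makes both finite. In particular, equivalent cycles have equal degree. For $N=1$ the condition says that the Puiseux branches $\xi(x)$ at infinity agree modulo $O(1/x)$, with multiplicities. This is Kontsevich's definition.

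**Constructibility.** There is a finite test for $\Phi_\Lambda=0$. Choose the data of §5.2. For each stratum, choose a compactification $\overline Y$ on which all the forms $\theta_i-\theta_j$ are good. Every point of $\overline Y$ is the centre of an arc in $Y$. By (5.1) and (G1), $\Phi_\Lambda=0$ if and only if
$$\sum_{j:\ y\notin\Pi(\theta_i-\theta_j)}n_j=0$$
for every stratum, every $i$ and every $y\in\overline Y$. This condition depends only on discrete data: the integers $n_j$, the coefficients of the pole divisors, and which intersections of boundary components are nonempty.

Lagrangian cycles form a constructible subset of the Chow variety. Let $B$ be an irreducible subvariety contained in it, and fix a cycle $\Lambda_0$. Choose the above data for $\Lambda_b-\Lambda_0$ at the geometric generic point of $B$, whose field is abstractly isomorphic to $\mathbb C$.

All these data are algebraic. They spread out over a variety dominating $B$, and the discrete data are constant on a dense open subset. So on a dense open subset of $B$, either every $\Lambda_b$ is equivalent to $\Lambda_0$ or none is. Noetherian induction proves (1).

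**Reduction modulo $p$.** Choose models of $X,M,P$ over $R$. Call a homomorphism $R\to\overline{\mathbb F}_p$ *bad* if the conclusion of (2) fails for it. Suppose that bad homomorphisms remain after inverting any nonzero element of $R$.

Enumerate $R\setminus\{0\}$ as $r_1,r_2,\dots$, and choose bad homomorphisms $\phi_\nu$ with $\phi_\nu(r_1\cdots r_\nu)\neq0$. Their characteristics tend to infinity, and they embed $R$ in the ultraproduct. This embedding extends to an isomorphism of $\mathbb C$ with the ultraproduct. Use that isomorphism in §3.1.

Corollary 4.2 gives $\mathcal A(M)\in P$. So almost all its reductions $\operatorname{cyc}(M_\nu)$ lie in $P(k_\nu)$, a contradiction. ∎

## 8. Computing spectral cycles

A spectral cycle can be assembled from the exponential factors on strata, with no reduction modulo $p$.

**Proposition 8.1.** Let $X=\bigsqcup S$ be a finite partition into smooth subvarieties, each closed in a principal open set. Suppose that $\Lambda_S$ is finite over $S$ and that $\operatorname{Act}_{\Lambda_S}=\Phi_M$ on $S(K)$. Then
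$$\Lambda=\sum_S(-1)^{\operatorname{codim}S}j_*i_*\Lambda_S$$
is a spectral cycle of $M$. Such data exist for every $M$.

*Proof.* The first claim follows from (4.2) and Lemma 2.1. The second follows from §5.2 applied to $\mathcal A(M)$. ∎

If $N$ is regular, each $\Lambda_S$ can be taken to be a multiple of the zero section. Then $\Lambda$ is conic, so it equals $CC(N)$ by Theorem A(3). By (3.2), translation by $d\varphi$ multiplies $\Phi_\Lambda$ by $e^\varphi$. So $j_*\tau_{d\varphi}CC(N)$ is a spectral cycle of $j_*(N\otimes E^{d\varphi})$. These are the modules treated in [IT] and [Ta].

**Example 8.2 (a component over the singular locus).** Let $M=j_*E^{d(y^2/x)}$ on $\mathbb A^2$. The closure of the family $\operatorname{graph}\big(d(y^2/x)+s\,dx/x\big)$ is
$$y=x\eta/2,\qquad s=x(\xi+\eta^2/4).$$
Its fibre at $s=0$ is the closure of the graph of $d(y^2/x)$, plus the cotangent fibre at the origin. Only the second component dominates the $(\xi,\eta)$-plane. So $\widehat M$ has rank one off the parabola $\xi+\eta^2/4=0$, although the phase $y^2/x-x\xi-y\eta$ has no critical point there.

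**Example 8.3 (irrational exponents).** Let $h$ be a homogeneous polynomial of degree $d\ge2$ on $\mathbb A^n$ with an isolated critical point. Let $M$ be the pull-back of the Airy module by $h$. By Lemma 2.1, the double cover $\{y\,dh:\ y^2=h\}$ is a spectral cycle. The stationary points are the solutions of $y\nabla h=w$, $y^2=h$.

For general $w$, there are $(d-1)^{n-1}$ lines through $0$ on which $\nabla h$ is parallel to $w$, and each carries $3d-2$ solutions. So $\widehat M$ has generic rank $(3d-2)(d-1)^{n-1}$. By Euler's identity, its exponential factors are $(\tfrac23-d)\,y^3$.

Finally, virtual modules are necessary in the second half of Theorem A(1).

**Proposition 8.4.** There is a smooth, closed, simply connected Lagrangian $L\subset T^*SL_2$ that is not a spectral cycle of any holonomic module.

*Proof.* Let $(u,q)$ be the first column of a matrix, and put
$$L=\{qy\,du+\tfrac23y^3\,dq:\ y^2=u\}.$$
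Since $u$ and $q$ do not vanish together, $y$ is a regular function on $L$. So $L$ is an $\mathbb A^1$-bundle over $\mathbb A^2_{y,q}\setminus\{0\}$, and it is finite of degree two over $SL_2$. It is Lagrangian because $\lambda|_L=d(\tfrac23qy^3)$.

Suppose that $L$ is a spectral cycle of a module $M$. By Theorem A(3), $M$ is a connection of rank two. Its monodromy is trivial, because $SL_2(\mathbb C)$ is simply connected.

Restrict $M$ to the lower triangular matrices $\mathbb G_m\times\mathbb A^1_q$, and take the Fourier transform in $q$. By Lemma 2.1 and Theorem B(1), the result has as a spectral cycle the conormal bundle of the smooth curve
$$\Gamma=\{(y^2,\tfrac23y^3):y\neq0\}.$$
By Theorem A(3) and Kashiwara's equivalence, this module is the direct image of a rank one connection on $\Gamma$. Its direct image to $\mathbb G_m$ is $M|_{q=0}$. Since $\Gamma\to\mathbb G_m$ is a connected double cover, the monodromy of $M|_{q=0}$ has trace zero. This is a contradiction. ∎

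By Corollary 4.2, $L$ is not the arithmetic support of a holonomic module either, contrary to [Ko, Conjecture 5]. Earlier counterexamples to that conjecture, and to the existence statement in the preprint [Do], are given by Kanel-Belov and Fedorov [KF]. Here the obstruction is already visible in the exponential factors.
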